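\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\RG}{R\Gamma}
\newcommand{\ovl}{\overline}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Iw}{Iw}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{The parity conjecture for $2$-adic Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

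Let $K$ be a number field and $V$ a $p$-adic representation of its absolute Galois group $G_K$. Suppose that $V$ is \emph{geometric} (unramified almost everywhere and de Rham above $p$) and \emph{symplectic} (equipped with a perfect alternating pairing with values in the cyclotomic character). The basic example is the Tate module of a polarized abelian variety. Attached to $V$ are the Bloch--Kato Selmer group $H^1_f(K,V)$ and the root number $w(V)=\pm1$. The \emph{parity conjecture} asserts that
$$s(V)=(-1)^{\dim H^1_f(K,V)-\dim H^0(K,V)}\,w(V)$$
is equal to $1$. We study it for $p=2$. We prove that $s(V)$ depends only on the semisimplified reduction of $V$, and that the conjecture holds over every quadratic extension of $K$. There is no condition on the dimension, the weights or the ramification of $V$. Granting the recently announced finiteness of Tate--Shafarevich groups of abelian varieties, we deduce the conjecture for all $2$-adic $V$.
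\smallskip

Section \ref{results} states the results and compares them with earlier work. The main one is Theorem \ref{main}, which is unconditional and is proved in sections \ref{det} to \ref{hecke}.

In section \ref{det} we consider functions of Galois representations which are limits of determinants of units in group rings. For $p=2$, such a function which is inverted by duality equals $1$ on symplectic representations with hyperbolic reduction; see \ref{rigid}.

Sections \ref{local} and \ref{signs} produce a function of this kind which agrees with $s(V)$ up to a sign depending only on the Weil--Deligne representation at $p$; see \ref{global}. For this we trivialize the determinant of the cohomology of $(\varphi,\Gamma)$-modules of any rank. In section \ref{hecke} the remaining sign is shown to be trivial by testing it on Hecke characters. Section \ref{dihedral} derives the full conjecture at $2$ from the finiteness of Tate--Shafarevich groups.
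\smallskip

Coefficients lie in a finite extension $E\subset\C_p$ of $\Q_p$, with ring of integers $\cO$, which we enlarge whenever necessary. We write $W$ for the ring of integers of the maximal unramified extension of $\Q_p$, $\kappa$ for the cyclotomic character, $V^\vee$ for $V^*(1)$, and $\ovl V$ for the semisimplified reduction of $V$ over $\ovl{\mathbb F}_p$. A basis of $\Z_p(1)$ is fixed. Uniformizers correspond to geometric Frobenius elements, and $\det_V$ is the determinant of a local representation $V$, viewed as a character of the multiplicative group.

\section{Selmer groups and root numbers}\label{results}

We first recall the definition of $w(V)$ from \cite{Ne1}. Let $(r,N)$ be the Weil--Deligne representation of $V$ at a finite place $v$, let $I$ be the inertia group and $\varphi$ a geometric Frobenius. With $\varepsilon(r)$ the constant of \cite{De} for a self-dual measure, put
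\begin{equation}\label{wv}
w_v(V)=\varepsilon(r)\det\bigl(-\varphi\mid r^I/(r^I)^{N=0}\bigr).
\end{equation}
If $K$ has $r_2$ complex places, then
$$w(V)=(-1)^{r_2\dim V/2+\nu(V)}\prod_{v\nmid\infty}w_v(V),\qquad
\nu(V)=\sum_{v\mid p}\sum_{i<0}i\dim_E\mathrm{gr}^iD_{\rm dR}(K_v,V).$$
The sign $s(V)$ is multiplicative in orthogonal sums. It is unchanged by induction to a subfield, by Shapiro's lemma and the inductivity of local constants.

\begin{thm}\label{main}
Let $K$ be a number field and $V$ a geometric symplectic $2$-adic representation of $G_K$. Assume that $\ovl V\simeq Y\oplus Y^*$ for some representation $Y$ over $\ovl{\mathbb F}_2$. Then $s(V)=1$.
\end{thm}

The hypothesis means that each self-dual irreducible representation has even multiplicity in $\ovl V$. It is preserved by induction, so it suffices to treat $K=\Q$.

\begin{cor}\label{cor}
Let $V$ and $V'$ be geometric symplectic $2$-adic representations of $G_K$, and let $L/K$ be a Galois extension of even degree.

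{\rm(i)} If $\ovl V\simeq\ovl{V'}$, then $s(V)=s(V')$.

{\rm(ii)} The parity conjecture holds for the restriction of $V$ to $G_L$.

{\rm(iii)} For any abelian variety $A$ over $K$, the corank of the $2^\infty$-Selmer group of $A_L$ is even if and only if the root number of $A_L$ is $1$. The same holds over $K$ if $[K(A[2]):K]$ is a power of $2$.
\end{cor}

\begin{proof}
For (i), apply the theorem to $V\oplus V'$. In (ii) we may replace $K$ by a subfield of index $2$ in $L$. Then $\Ind_L^KV$ is the sum of $V$ and a quadratic twist of $V$, and its reduction is $\ovl V\oplus\ovl V^*$. For (iii), take the Tate module of $A$. Under the last assumption its reduction is trivial and has even dimension.
\end{proof}

\begin{rem}
For elliptic curves, (ii) is due to Kramer and Tunnell \cite{KT} and T.~and V.~Dokchitser \cite{DD}, and the invariance of $s$ under isomorphisms of $2$-torsion is due to Green and Maistret \cite{GM}. Morgan \cite{Mo} proved (ii) for hyperelliptic Jacobians under conditions on their reduction. For semistable Jacobians of genus $2$, see \cite{DM} and \cite{Ge}.

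Statement (i) is the relative parity conjecture for congruent representations. Its study goes back to Mazur and Rubin \cite{MR} and Nekov\'a\v r \cite{Ne3}. For odd $p$, it is proved in \cite{BKNO} in rank two when $p$ splits completely in $K$, and in \cite{GJS} under a Panchishkin condition and Iwasawa-theoretic hypotheses.
\end{rem}

To remove the assumption on $\ovl V$ we use the following statement.
\smallskip

\noindent(F)\quad\emph{Abelian varieties over number fields have finite Tate--Shafarevich groups.}

\begin{thm}\label{full}
Assume {\rm(F)}. Then $s(V)=1$ for every number field $K$ and every geometric symplectic $2$-adic representation $V$ of $G_K$.
\end{thm}

\begin{rem}
A proof of (F) was announced by OpenAI in 2026; we quote this from \cite{Ge}, \S1. We have not checked that proof, so we keep (F) as a hypothesis. It plays no role in \ref{main} and \ref{cor}. The same source reports announced proofs of the rank formula and of the functional equation, which together would give the parity of the rank of abelian varieties. In Theorems \ref{main} and \ref{full}, $V$ need not come from an abelian variety, or even from geometry.
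\end{rem}

\begin{exmp}
Let $A$ be an elliptic curve over a totally real field and $V=\mathrm{Sym}^{2k+1}V_2(A)(-k)$. Then $\ovl V$ factors through a subgroup of $S_3$, so one of $V$ and $V\oplus V_2(A)$ satisfies the hypothesis of \ref{main}. Since $s(V_2(A))=1$ by \cite{GM}, we get $s(V)=1$ unconditionally for all $k$.
\end{exmp}

\section{Determinantal functions}\label{det}

Let $G$ be a finite group and $T$ a representation of $G$ which is free of finite rank over $\cO/p^m$ or over $E$. For $x\in K_1(W[G])$ we write $x(T)$ for the determinant of $x$ on $T$, after extending scalars from $\cO$ to $\cO W$.

Let $\mathcal G$ be a profinite group, and $u$ a function from its continuous $p$-adic representations to $\C_p^\times$. We call $u$ \emph{determinantal} if, for any $m$ and any finite set of stable lattices $T_i\subset V_i$, there are a finite quotient $G$ of $\mathcal G$ acting on all $T_i/p^m$ and an $x\in K_1(W[G])$ with
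$$u(V_i)\equiv x(T_i/p^m)\pmod{p^m}\quad\text{for all }i.$$
Here $G$ can always be enlarged, since the rings $W[G]$ are semilocal. Determinantal functions are multiplicative in exact sequences. They form a group, closed under pointwise limits.

In the rest of this section $p=2$. Let $Q$ be a finite $2$-group, $\mathcal C$ its set of conjugacy classes, and $K_1^0$ the kernel of $K_1(W[Q])\to\ovl{\mathbb F}_2^\times$. Let $\Fr$ be the Frobenius of $W$ and put $\Phi(\sum a_gg)=\sum\Fr(a_g)g^2$. The integral logarithm $\Log=(1-\frac12\Phi)\log$ of Oliver and Taylor gives an exact sequence
\begin{equation}\label{oliver}
1\to\{\pm1\}\times Q^{\rm ab}\to K_1^0\xrightarrow{\ \Log\ }W[\mathcal C]\to0 .
\end{equation}
Moreover, an element of $K_1(W[Q])$ is determined by its values on representations in characteristic $0$. Both facts follow from \cite{Ol}, Theorems 6.6, 7.4 and 8.7, by passing to the limit over finite unramified coefficient rings. Indeed, at a finite level $SK_1$ and the cokernel of $\Log$ are finite, and both die in an unramified extension of sufficiently divisible degree.

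\begin{lem}\label{twogroup}
Let $\omega\colon Q\to\{\pm1\}$ be a character, and $\tau$ an automorphism of $Q$ which preserves $\omega$ and has inner square. Let $\iota$ be the involution of $K_1(W[Q])$ induced by $g\mapsto\omega(g)\tau(g)^{-1}$. Let $U$ be a representation of $Q$, free over $\cO/8$, with $U\simeq(U\circ\tau)^*\otimes\omega$. If $x\cdot\iota x=1$, then for some sign and some $g\in Q^{\rm ab}$ with $\tau(g)=g$ and $\omega(g)=1$, we have
$$x(U)\equiv\det(\pm g\mid U)\pmod4.$$
\end{lem}

\begin{proof}
The image of $x$ in $\ovl{\mathbb F}_2^\times$ has square $1$, so $x\in K_1^0$. Let $j$ be the permutation $g\mapsto\tau(g)^{-1}$ of $\mathcal C$. It commutes with $\Phi$. Write $b=\Log x=b_++b_-$, where $b_\pm$ is supported on the classes with $\omega=\pm1$. Since $\log$ commutes with $\iota$ and $\omega$ is trivial on squares, one finds
$$\Log(\iota x)=j(b_++\Phi b_--b_-).$$
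Thus $\Log(x\cdot\iota x)=0$ is equivalent to
\begin{equation}\label{anti}
jb_-=b_-,\qquad b_++jb_++\Phi b_-=0.
\end{equation}

Let $\sigma$ be a positive power of $\Fr$ which fixes $x$ and $\cO\cap W$. Extend it to $\cO W$ so that it fixes $\cO$. Choose $\theta\in W$ with $\sum_{i=0}^3\sigma^i\theta=1$. Then $b'=\Fr(\theta)b_++\theta b_-$ again satisfies (\ref{anti}), and $\sum_{i=0}^3\sigma^ib'=b$. Take $y\in K_1^0$ with $\Log y=b'$. By (\ref{oliver}) there are $t,t'\in\pm Q^{\rm ab}$ such that
$$y\cdot\iota y=t,\qquad x=t'\prod_{i=0}^3\sigma^iy .$$
Put $a=y(U)$. The hypothesis on $U$ gives $(\iota y)(U)=a$, so $a^2=t(U)$ is fixed by $\sigma$. A square root of $1$ modulo $8$ in $\cO W$ is $\pm1$ modulo $4$. Hence $\sigma a\equiv\pm a$ and
$$x(U)\equiv t'(U)a^4=(t't^2)(U)\pmod4 .$$
Finally $\iota t=t$, so $(t't^2)\cdot\iota(t't^2)=x\cdot\iota x=1$. Writing $t't^2=\pm g$, this says that $\omega(g)=1$ and $\tau(g)=g$.
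\end{proof}

For a finite set of primes $S$, let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$.

\begin{prop}\label{rigid}
Let $V$ be a symplectic $2$-adic representation of $G_\Q$, unramified almost everywhere, with $\ovl V\simeq Y\oplus Y^*$. Let $S$ be sufficiently large. If $u$ is a determinantal function on $G_S$ such that $u(V')u(V'^\vee)=1$ for all $V'$, then $u(V)=1$.
\end{prop}

\begin{proof}
Let $\omega$ be the quadratic character of $\Q(i)$. As $\sqrt5\in W$, we have $\kappa=\omega\mu^2$ for a character $\mu$ with values in $1+2W$, unramified outside $2$. The function $u'(V')=u(V'\otimes\mu)$ is determinantal and is inverted by $V'\mapsto V'^*\otimes\omega$.

The representation $V\otimes\mu^{-1}$ has an alternating form with multiplier $\omega$. We may assume that it has a self-dual stable lattice $T$. Indeed, let $T_0$ be maximal among the stable lattices contained in their duals, and let $\pi$ be a uniformizer. Then $\pi T_0^*\subset T_0$, and $T_0+\sqrt\pi\,T_0^*$ is self-dual over $\cO[\sqrt\pi]$.

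Let $G_0$ be a finite quotient of $G_\Q$ through which $T/8$ and $\omega$ factor. By Solomon's theorem (\cite{Is}, 8.10), an odd multiple of the trivial character of $G_0$ is an integral combination of characters $\Ind_H^{G_0}1$. Here $H=C\rtimes P$, with $C$ cyclic of odd order and $P$ a $2$-group. Since $u(V)^2=1$, it suffices to show that $u'(T\otimes\Ind_H^{G_0}E)\equiv1\pmod4$ for each such $H$.

Let $\chi$ be a character of $C$, with stabilizer $C\rtimes P_\chi$, and let $G_L\subset G_\Q$ be the inverse image of this stabilizer. Extend $\chi$ trivially on $P_\chi$. The $\chi$-part of $T/8$ is $\chi\otimes U_\chi$, where $G_L$ acts on $U_\chi$ through a $2$-group. We have $U_{\chi^{-1}}\simeq U_\chi^*\otimes\omega$ and
\begin{equation}\label{orbits}
T/8\otimes\Ind_H^{G_0}1\simeq\bigoplus_{\chi\bmod P}\Ind_L^\Q(\chi\otimes U_\chi).
\end{equation}
Choose a finite $2$-group quotient $Q$ of $G_L$ through which $U_\chi$ and $\omega$ factor, the same for $\chi$ and $\chi^{-1}$.

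Suppose that $\chi\ne1$ is inverted by an element $\tau$ of $P$. Then $G_L$ and $\tau$ generate a group $G_F$ with $[L:F]=2$, and we choose $Q$ more carefully. The rank $n$ of $U_\chi$ is the sum of the multiplicities of $\chi$ and $\chi^{-1}$ in $Y$, so it is even. The representation $\Ind_L^F(\chi\otimes U_\chi)$ has a perfect alternating form with multiplier $\omega$, so its determinant is $\omega^n=1$. By the formula for the determinant of an induced representation, $\det U_\chi$ is trivial on the image of the transfer $G_F^{\rm ab}\to G_L^{\rm ab}$. This image is all of $(G_L^{\rm ab})^\tau$, because the identity component of the id\`ele class group has trivial $H^1$ (\cite{NSW}, \S8.2). By compactness, we can take $Q$ stable under $\tau$ and so large that
\begin{equation}\label{kill}
\det U_\chi\text{ is trivial on }(Q^{\rm ab})^\tau .
\end{equation}

Now let $G$ be a finite quotient of $G_\Q$ which maps onto $G_0$ and acts on all the modules $\Ind_L^\Q(\chi\otimes W[Q])$. Let $S$ contain $2$ and the primes ramified in $G$ or in $V$. Approximate $u'$ modulo $2^m$ on the lattices $T\otimes\Ind_H^{G_0}1$ and on the irreducible representations $\rho$ of $G$, and project to $G$. We get $x\in K_1(W[G])$ which computes $u'$ modulo $8$ on the modules (\ref{orbits}), and for which
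$$a_\rho=x(\rho)\,x(\rho^*\otimes\omega)\equiv1\pmod{2^m}.$$
For large $m$, the central element acting on each $\rho$ by $a_\rho^{-1/(2\dim\rho)}$ lies in $1+8W[G]$. Multiplying $x$ by it, we may assume that all $a_\rho$ equal $1$.

The bimodule $\Ind_L^\Q(\chi\otimes W[Q])$ takes $x$ to an element $x_\chi\in K_1(W[Q])$, and the value of $x$ on (\ref{orbits}) is $\prod x_\chi(U_\chi)$. The relations between the $x_\chi$ used below follow from $a_\rho=1$, since they can be checked in characteristic $0$.

If $\chi$ and $\chi^{-1}$ lie in different orbits, then $x_{\chi^{-1}}\cdot\iota x_\chi=1$, with $\iota$ formed for $\tau=\mathrm{id}$. So their two factors cancel. Otherwise $x_\chi\cdot\iota x_\chi=1$, where $\tau=\mathrm{id}$ if $\chi=1$ and $\tau$ is as above if $\chi\neq1$. In both cases $U_\chi$ has even rank, and Lemma \ref{twogroup} gives $x_\chi(U_\chi)\equiv\det(g\mid U_\chi)\pmod 4$. This is $1$ by (\ref{kill}) if $\chi\ne1$. It is also $1$ if $\chi=1$, because $\omega(g)=1$ and so $g$ preserves the alternating form on $U_1$.
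\end{proof}

\begin{rem}
The use of the integral logarithm to control the signs of determinants on symplectic characters of finite groups is due to Cassou-Nogu\`es and Taylor \cite{CT}.
\end{rem}

\section{Local trivializations}\label{local}

In this section and the next, $p$ is any prime. We write $[C]$ for the determinant line of a perfect complex $C$, and identify $[C^*]$ with $[C]^{-1}$ compatibly with exact triangles. The symbol $\doteq$ means equality up to a non-zero factor depending only on the dimensions of the representations involved. For representations of $G_\Q$, the factor may also depend on the dimensions $d^\pm$ of the eigenspaces of complex conjugation. Signs which depend only on Euler characteristics are absorbed in this way.

Let $P$ be a functor such as $\RG(\Q_\ell,-)$ or the identity. For $\Lambda=(\Z/p^m)[G]$ with $G$ a finite quotient of the Galois group, $P(\Lambda)$ is perfect and $P(T)=P(\Lambda)\otimes^L_\Lambda T$. Consider a family of bases of the lines $[P(V)]\otimes\C_p$. We call it \emph{determinantal} if, on any finite set of lattices and modulo any $p^m$, it is induced by one trivialization of the virtual object $P(\Lambda)\otimes W$ (\cite{FK}, \S1.2). The quotient of two such families is a determinantal function.

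\begin{prop}\label{away}
Let $\ell\ne p$. There is a determinantal family of bases $\epsilon_\ell(V)$ of $[\RG(\Q_\ell,V)]$ with the following properties.

{\rm(i)} It is multiplicative in exact sequences.

{\rm(ii)} Under Tate duality, $\epsilon_\ell(V)\epsilon_\ell(V^\vee)=\det_V(-1)$.

{\rm(iii)} If $V$ is irreducible and ramified, so that $\RG(\Q_\ell,V)=0$, then $\epsilon_\ell(V)=\varepsilon(V)^{-1}$.
\end{prop}

\begin{proof}
Use an additive character of conductor $\Z_\ell$, and put $\varepsilon_0(V)=\varepsilon(r)\det(-\varphi\mid r^I)$. For a finite quotient $G$ of $G_{\Q_\ell}$, the function $\varepsilon_0$ on representations of $G$ is the determinant of a unit of $R[G]$. Here $R\subset W$ is finite over $\Z_p$ and depends only on the order of the wild inertia group. This is Taylor's theorem on Galois Gauss sums \cite{Ta}, extended to wild extensions in \cite{HW}; see also \cite{Ka}.

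Let $\mathcal G$ be the image of $G_{\Q_\ell}$ acting on finitely many lattices and on the unramified $\Z_p$-extension. By compactness, one unit of $R[[\mathcal G]]$ gives $\varepsilon_0$ on all representations of $\mathcal G$ with finite image. Any irreducible representation of $\mathcal G$ is such a representation twisted by a character $\mu$ of the unramified $\Z_p$-extension. The determinant of the unit and $\varepsilon_0$ are bounded power series in $\mu$ which agree at all $\mu$ of finite order. So they agree, and $\varepsilon_0$ is determinantal.

Since $\RG(\Q_\ell,V)$ is the fibre of $1-\varphi$ on $\RG(I,V)$, its determinant has a canonical basis $\theta(V)$, which is determinantal and multiplicative. Put $\epsilon_\ell=\varepsilon_0^{-1}\theta$. Then (i) and (iii) are clear, and it suffices to check (ii) for irreducible $V$. For ramified $V$ it is the functional equation of $\varepsilon$. If $V$ is unramified and $\varphi$ acts by $\alpha\ne1,\ell^{-1}$, then $\theta(V)=(1-\alpha)/(1-\ell\alpha)$ and $\varepsilon_0(V)=-\alpha$. Hence
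$$\theta(V)\theta(V^\vee)=\ell^{-1}=\varepsilon_0(V)\varepsilon_0(V^\vee).$$
The two remaining values of $\alpha$ follow by continuity.
\end{proof}

Now let $\ell=p$. Let $D$ be a $(\varphi,\Gamma)$-module of rank $d$ over the Robba ring in the variable $z$, and put $t=\log(1+z)$. The module $\det D$ is generated by a unique $E$-line $\cM(D)$ stable under $\varphi$ and $\Gamma$. These act on it through a character $\det_D$ of $\Q_p^\times$. If $D$ comes from a Galois representation $V$, then $\cM(D)$ consists of the invariants of $\ker\kappa$ in $\det V\otimes\widehat W$. So $\cM(D)\otimes\C_p=\det V\otimes\C_p$.

\begin{prop}\label{atp}
There are bases $\epsilon_p(D)$ of $[\RG(D)]\otimes\cM(D)$ with the following properties.

{\rm(i)} If $0\to D'\to D\to D''\to0$ is exact, then $\epsilon_p(D)\doteq\epsilon_p(D')\epsilon_p(D'')$.

{\rm(ii)} Under Tate duality, $\epsilon_p(D)\epsilon_p(D^\vee)\doteq\det_D(-1)$.

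{\rm(iii)} The resulting bases of $[\RG(\Q_p,V)]\otimes\det V$ form a determinantal family.
\end{prop}

\begin{rem}
These are some of the properties predicted by Kato's local $\varepsilon$-conjecture (see \cite{FK}, \cite{Na1}); we prove no interpolation formula. The idea of looking for $\epsilon_p(D)$ in $\det D^{\psi=0}$ is Nakamura's \cite{Na2}, who carried it out in rank two. The bases $b_n$ below occur in \cite{Co2} and \cite{KPX}.
\end{rem}

The proof takes up the rest of this section. Write $\sigma_a\in\Gamma$ for the element corresponding to $a\in\Z_p^\times$, and let $\Delta$ be the torsion subgroup of $\Gamma$. Put $q=4$ if $p=2$ and $q=p$ otherwise, and
$$\gamma=\sigma_{\exp(q)},\quad\gamma_n=\sigma_{\exp(p^n)},\quad X=\gamma-1,\quad X_n=\gamma_n-1 .$$
From now on $\iota$ is the involution $\gamma\mapsto\gamma^{-1}$ of the disc $|X|<1$. We use the following results of \cite{KPX} (3.1.1, 3.3.2, 4.2.9 and \S4.4), which also hold with affinoid coefficients.
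\smallskip

(a) The complex $\Iw(D)$ given by $\psi-1\colon D^\Delta\to D^\Delta$ in degrees $1,2$ is perfect on the disc, with fibre $\RG(D)$ at $X=0$. Its $H^2$ is finite over the coefficient ring. Tate duality extends to an $\iota$-sesquilinear duality between $\Iw(D)$ and $\Iw(D^\vee)$.

(b) The module $\cD=(D^{\psi=0})^\Delta$ is a vector bundle of rank $d$ near the boundary of the disc.

(c) Let $\{\,,\}$ be the residue pairing between $D$ and $D^\vee$. There is a unique sesquilinear pairing between the corresponding bundles with $\res(\langle x,y\rangle\,d\gamma/\gamma)=\{x,y\}$. Its pull-back by $\varphi-1$ is, up to an absolute constant, the duality pairing on $H^1(\Iw)$.
\smallskip

Near the boundary, the two $H^1$ are bundles of rank $d$ in perfect duality. So (c) shows that $\varphi-1$ identifies $\Iw(D)$ with $\cD[-1]$ there. Hence the line bundle $\cL(D)=[\Iw(D)]^{-1}$ extends $\det\cD$ to the disc. It is free by Lazard's theorem, and we choose a generator $\lambda$.

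Let $J\subset(0,1)$ be a compact interval close to $1$ with endpoints in $p^\Q$, possibly a single point. Let $D_J$ be the restriction of $D$ to $|z|\in J$, and let $A_n(J)$ be the annulus $|X_n|\in J$ in the disc. For $x\in D_J$ put
$$b_n(x)=\sum_{\sigma\in\Delta}\sigma\bigl((1+z)\varphi^n(x)\bigr).$$
Below, $o(1)$ is a term whose supremum norm or operator norm tends to $0$ as $n\to\infty$.

\begin{lem}\label{bases}
Let $e=(e_i)$ be a basis of $D_J$. For large $n$, the $b_n(e_i)$ form a basis of $\cD$ on $A_n(J)$. If $e'=eM(z)$ is another basis, then $b_n(e')=b_n(e)(M(X_n)+o(1))$.
\end{lem}

\begin{proof}
By the construction of the bundle $\cD$, its sections over $A_n(J)$ are the $\Delta$-invariants of
$$\bigoplus_{a\in(\Z/p^n)^\times}(1+z)^a\varphi^n(D_J).$$
This $\Gamma$-module is induced from the summand $a=1$, which we identify with $D_J$. Under this identification $\gamma_n$ acts by $x\mapsto(1+z)^{u_n}\gamma_n(x)$, where $u_n=(\exp(p^n)-1)/p^n$ tends to $1$. The original action of $\gamma_n$ on $D_J$ tends to the identity in operator norm. Therefore $X_n$ acts as $z(1+o(1))$, and $X_n^k$ acts as $z^k(1+o(1))$ uniformly in $k\in\Z$. Summing Laurent series, we get
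\begin{equation}\label{est}
g(X_n)=g(z)+|g|\,o(1)
\end{equation}
as operators, uniformly in the function $g$ on the annulus. So the map $(g_i)\mapsto\sum g_i(X_n)e_i$ differs by $o(1)$ from the isomorphism $(g_i)\mapsto\sum g_i(z)e_i$. Both assertions follow.
\end{proof}

A unit $f$ on a closed annulus centred at $X=0$ factors uniquely as
$$f=\ct(f)\,X^af^+f^-.$$
Here $\ct(f)$ is a constant, $|f^\pm-1|<1$, and $f^+-1$ and $f^--1$ involve only positive and only negative powers of $X$ respectively. The factorization is multiplicative and can be computed on any circle in the annulus. If $f=1+o(1)$, then $a=0$ and the other three factors are $1+o(1)$. We call $X^af^-$ the \emph{polar factor} of $f$.

Fix a generator $e_0$ of $\cM(D)$ and a basis $e$ of $D$ with $\bigwedge e_i=e_0$. Define a unit $f_n$ on $A_n(J)$ by
$$\beta_n={\det}_D(p)^{-n}\bigwedge b_n(e_i)=f_n\lambda .$$
Take $J=[r,r^{1/p}]$. We have $A_{n+1}(r)=A_n(r^{1/p})$ and $b_{n+1}(e)=b_n(\varphi e)$, and the matrix of $\varphi$ has determinant $\det_D(p)$. By Lemma \ref{bases}, $f_{n+1}/f_n=1+o(1)$ on this circle. Hence $\ct(f_n)$ has a non-zero limit, the exponent $a$ stabilizes, and $f_n^-$ converges uniformly on $|X|\ge1$.

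Let $\Pi(D)$ be the limit of the polar factors. Define $\epsilon_p(D)$ by the isomorphism
$$\cM(D)\to[\RG(D)]^{-1},\qquad e_0\mapsto\lim_n\ct(f_n)\,\lambda(0).$$
Neither depends on $\lambda$, and by Lemma \ref{bases} neither depends on $r$ or $e$.

\begin{lem}\label{polar}
We have $\Pi(D)=1$.
\end{lem}

\begin{proof}
We first show that $\Pi(tD)=\Pi(D)$. The quotient $D/tD$ is the direct limit of the products $\prod_{m\ge m_0}D_m$, where $D_m$ is the Sen module over $\Q_p(\mu_{p^m})$, and $\psi$ acts by normalized traces. So $\psi-1$ is surjective on it, with kernel $\varprojlim D_m$. A character of $\Gamma$ occurs in this kernel with the multiplicity of its weight as a root of the Sen polynomial $P$, which is monic of degree $d$. Thus
$$\cL(tD)=P(\nabla)\cL(D),\qquad\nabla=q^{-1}\log\gamma=p^{-n}\log(1+X_n).$$
Choose $r$ so that $t$ has no zero on $|z|=r$. On $A_n(r)$ we then have $P(\nabla)=\nabla^d(1+o(1))$, because $|\nabla|\to\infty$. Since $\det_{tD}(p)=p^d\det_D(p)$, Lemma \ref{bases} shows that the element $\beta_n$ for the basis $te$ of $tD$ is $\nabla^d(1+o(1))$ times the one for $e$. So the two functions $f_n$ have quotient $1+o(1)$, as required.

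Next let $D_\alpha$ be $D$ with $\varphi$ multiplied by a non-zero constant $\alpha$. We show that $\Pi(D_\alpha)=\Pi(D)$. The bundle $\cD$ and the $\beta_n$ are unchanged, and $\cL(D_\alpha)=g_\alpha\cL(D)$ for a unit $g_\alpha$ near the boundary. The polar factor of $g_\alpha$ is determined by the numbers
$$\rho_k(\alpha)=\res(X^k\,dg_\alpha/g_\alpha),\qquad k\ge0,$$
which have absolute value at most $1$. Let $\alpha$ vary in a closed annulus $B$. By (a)--(c) with affinoid coefficients, for $r_1$ close to $1$ the $\cL(D_\alpha)$ form a line bundle on $B\times\{|X|\le r_1\}$, which $\lambda$ trivializes over $|X|=r_1$. This bundle admits a connection $\partial$ in the direction of $X$, since the base is affinoid. Then $\rho_k=-\res(X^k\partial\lambda/\lambda)$ is analytic on $B$. So $\rho_k$ is a bounded analytic function on $\mathbb G_m$. It is therefore constant, and $\rho_k(1)=0$.

Finally let $k=|\Delta|$. As $t^kD=(D\otimes\kappa^k)_{p^k}$, we get $\Pi(D\otimes\kappa^k)=\Pi(D)$. Twisting by $\kappa^k$ replaces $f_n(\gamma)$ by $f_n(v\gamma)$, with $v=\exp(-kq)$. Hence $\Pi=\Pi(D)$ satisfies $\Pi(v\gamma)=v^a\Pi(\gamma)$. Since $v$ is not a root of unity, the expansion at infinity gives $\Pi=\gamma^a$. But $\Pi$ has neither a zero nor a pole at $\gamma=0$, where $|X|=1$. So $a=0$.
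\end{proof}

\begin{proof}[Proof of \ref{atp} {\rm(i)} and {\rm(ii)}]
For (i), use a basis of $D$ adapted to the exact sequence.

For (ii), choose the basis $e^\vee$ of $D^\vee$ so that $\sigma_{-1}e^\vee$ is dual to $e$. Its exterior product is $\det_{D^\vee}(-1)$ times the element dual to $e_0$. The pairing of $(1+z)^a\varphi^n(x)$ with $(1+z)^b\varphi^n(y)$ is zero unless $p^n$ divides $a+b$, and it is $\{x,y\}$ if $a+b=0$. For $0\le j<p^n/q$, the estimate (\ref{est}) therefore shows that
$$\{\gamma^jg(X_n)b_n(e_i),\,b_n(e_k^\vee)\}$$
is zero if $j\ne0$, and equals $|\Delta|\,\delta_{ik}\res(g\,dz/(1+z))+|g|\,o(1)$ if $j=0$. Likewise $\res(\gamma^jg(X_n)\,d\gamma/\gamma)$ is zero if $j\ne0$, and equals $\res(g\,dz/(1+z))$ if $j=0$. By (c) and residue duality on the circle $A_n(r)$,
$$\langle b_n(e_i),b_n(e_k^\vee)\rangle=|\Delta|\,\delta_{ik}+o(1).$$
Take determinants and use $\det_D(p)\det_{D^\vee}(p)=1$. This gives
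$$f_n\cdot\iota(f_n^\vee)\cdot\langle\lambda,\lambda^\vee\rangle\doteq1+o(1),$$
where $\langle\lambda,\lambda^\vee\rangle$ is a unit on the whole disc.

Now apply $\ct$. The involution $\iota$ fixes $X=0$ and exchanges $X=\infty$ with $X=-1$. So $\ct(\iota f)=\ct(f)f^-(-1)$ when $a=0$. By Lemma \ref{polar}, $\ct(\iota f_n^\vee)$ and $\ct(f_n^\vee)$ have the same limit, and (ii) follows.
\end{proof}

For (iii) we need $\ct$ with finite coefficients. A unit of $(\cO/p^m)((X))$ is uniquely a unit power series times a quotient of distinguished polynomials. Let $\ct$ be the constant term of the power series. For integral units near the boundary of the disc, this is the reduction of the previous $\ct$.

\begin{lem}\label{ct}
Let $\Lambda=(R/p^m)[G]$, where $G$ is finite and $R\subset W\cap\cO$ is the ring of integers of a finite extension of $\Q_p$. For any $\mathbf f\in K_1(\Lambda((X)))$ there is an $x\in K_1(\Lambda)$ with $x(T)=\ct(\mathbf f(T))$ for all representations $T$ of $G$ free over $\cO/p^m$.
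\end{lem}

\begin{proof}
Up to a power of $X$, we can represent $\mathbf f$ by an element of $\Lambda[[X]]$. Multiplication by it remains injective after tensoring with any finite $\Lambda$-module. So its cokernel $N$ is a finite projective $\Lambda$-module, on which $X$ induces a nilpotent endomorphism $X_N$. The map $X-X_N$ on $N[[X]]$ has the same cokernel. By the localization sequence, $\mathbf f=(X-X_N)\,\mathbf f^+$ with $\mathbf f^+\in K_1(\Lambda[[X]])$. The determinant of $X-X_N$ on $N\otimes_\Lambda T$ is a distinguished polynomial, so we can take $x=\mathbf f^+(0)$.
\end{proof}

\begin{proof}[Proof of \ref{atp} {\rm(iii)}]
Fix $m$, finitely many lattices, and a ring $\Lambda=(\Z/p^m)[G]$ acting on their reductions. Fontaine's $(\varphi,\Gamma)$-module $\mathbb D$ of $\Lambda$ is free over $\Lambda((z))$ on one element $\mathbf e$, by the normal basis theorem. The proof of Lemma \ref{bases}, with the $z$-adic topology, shows that $b_n(\mathbf e)$ is a basis of $(\mathbb D^{\psi=0})^\Delta$ over $\Lambda((X))$ for large $n$.

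The Iwasawa cohomology complex $\Iw(\Lambda)$ for the cyclotomic $\Z_p$-extension is perfect over $\Lambda[[X]]$, and its class in $K_0$ is minus that of $\Lambda[[X]]$. Fontaine's isomorphism and $\varphi-1$ identify $\Iw(\Lambda)[1/X]$ with $(\mathbb D^{\psi=0})^\Delta[-1]$ (\cite{Co1}, VI.1). Choose an isomorphism of virtual objects $\boldsymbol\lambda$ from $\Lambda[[X]]$ to $\Iw(\Lambda)[1]$. Then $b_n(\mathbf e)=\mathbf f_n\boldsymbol\lambda$ with $\mathbf f_n\in K_1(\Lambda((X)))$.

Let $T\subset V$ be one of the lattices. Fix an $\cO$-basis of $T$, with exterior product $e_0\in\cM(D)\otimes\C_p$. Modulo $p^m$, the elements $\mathbf e$ and $\boldsymbol\lambda$ induce a basis of the $(\varphi,\Gamma)$-module of $T$ and a generator of $[\Iw(T)]^{-1}$. Lift the first to an overconvergent basis $e'$, using \cite{CC}. Lift the second to a generator $\lambda$; it generates $\cL(D)$ as well (\cite{KPX}, \S4.4). Write
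$$\bigwedge e_i'=h(z)e_0,\qquad\bigwedge b_n(e_i')=f_n'\lambda .$$
The matrices of $\Gamma$ in the basis $e'$ are integral. So for large $n$, $b_n(e')$ is a basis on the whole annulus $r\le|X_n|<1$, and also over its ring of bounded functions (\cite{Co2}, V.1). Hence $f_n'$ is a unit there which reduces to $\mathbf f_n(T/p^m)$. By Lemma \ref{bases}, and since $\ct(h(X_n))=\ct(h)$,
$$\ct(f_n')={\det}_V(p)^n\ct(h)\ct(f_n)\,(1+o(1)).$$
Fix $n$ large. By Lemma \ref{ct}, $\ct(f_n')$ is given modulo $p^m$ by an element of $K_1(\Lambda)$ independent of $T$. So is $\det_V(p)$. It remains to treat $\ct(h)$.

Choose $R\subset W$, with finite residue field $k$, so that the extension of $k((z))$ cut out by $G$ is totally ramified. After enlarging $k$, local class field theory makes $-z$ a norm from this extension. So the extension is defined by an Eisenstein polynomial with constant term $-z$. Lift this polynomial to $R[[z]]$, keeping its constant term and the divisibility of its lower coefficients by $z$, and let $z'$ be a root. Over $(R/p^m)((z'))$ the module $\mathbb D$ becomes constant, and $\mathbf e$ becomes a unit $\mathbf h$ of $(\Lambda\otimes R)((z'))$ with $\mathbf h(T/p^m)\equiv h$.

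By Lemma \ref{ct} it now suffices to see that $\ct(h)$ is the same for the variable $z'$ as for $z$. This is clear for unit power series, because $z\in z'R[[z']]$. It remains to consider $z-a$ with $0<|a|<1$. Its distinguished factor in the variable $z'$ is the Eisenstein polynomial specialized at $z=a$, which has constant term $-a$. This is also the value of $z-a$ at $z'=0$. So $\ct(z-a)=1$ in both variables.
\end{proof}

\section{Lagrangians and signs}\label{signs}

Let $C$ be a complex over $E$ with finite-dimensional cohomology in degrees $0,1,2$. Suppose it has a graded skew-symmetric pairing $C\otimes C\to E[-2]$ which is perfect on cohomology. Then $H^1(C)$ is a quadratic space.

A \emph{Lagrangian} of $C$ consists of a complex $U$ with cohomology in the same degrees, a map $U\to C$, and a graded skew-symmetric null-homotopy of the induced pairing, such that the resulting triangle $U\to C\to U^*[-2]$ is exact. It gives a basis $o_U$ of $[C]=[U][U]^{-1}$. The image $L_U$ of $H^1(U)$ in $H^1(C)$ is its own orthogonal. We write $h^i$ for $\dim H^i$.

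\begin{lem}\label{orient}
For two Lagrangians, $o_U/o_{U'}=(-1)^n$, where
$$n=\dim L_U/(L_U\cap L_{U'})+h^2(U)+h^2(U').$$
\end{lem}

\begin{proof}
Replace the complexes by their cohomology. For $L=L^\perp$ in $H^1(C)$, let $o_L$ be the basis attached to $H^0(C)\oplus L[-1]$. An isometry taking $L$ to $L'$ has determinant $(-1)^{\dim L/(L\cap L')}$, and this is $o_L/o_{L'}$. So we must show that $o_U=(-1)^{h^2(U)}o_{L_U}$.

The homotopy is now a pairing $U\otimes U\to E[-3]$, perfect on the kernel of $U\to C$. Split off this kernel and decompose the rest into hyperbolic planes. There remain two cases in which there is something to prove:
$$C=E\oplus E[-2],\quad U=E[-2];\qquad\text{and}\qquad C=0,\quad U=E[-1]\oplus E[-2].$$
Consider the complex with basis $a$; $e,f$; $b$ in degrees $0$; $1$; $2$, with $da=\xi e$ and $df=\xi b$ for some $\xi\in E$. Give it the hyperbolic pairing with $\langle e,f\rangle=-\langle a,b\rangle=1$. It has Lagrangians $U_1$, $U_2$, $U_3$ spanned by $\{a,e\}$, $\{f,b\}$, $\{e,b\}$. The ratios of the $o_{U_i}$ can be computed on the terms of the complexes, so they do not depend on $\xi$. For $\xi\ne0$, $U_1$ and $U_2$ are acyclic, so $o_{U_1}=o_{U_2}$. For $\xi=0$, a reflection exchanges $U_2$ and $U_3$. Thus $o_{U_3}=-o_{U_1}$. For $\xi=0$ this is the first case, and for $\xi\ne0$ it is the second.
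\end{proof}

Let $V$ be a symplectic representation of $G_{\Q_\ell}$, de Rham if $\ell=p$. The cup product makes $\RG(\Q_\ell,V)$ a complex as above. Let $o_f(V)$ be the basis $o_L$ for $L=H^1_f(\Q_\ell,V)$. We trivialize $\det V$ by the symplectic volume, so that $\epsilon_\ell(V)$ is a basis of $[\RG(\Q_\ell,V)]$ also for $\ell=p$.

\begin{lem}\label{metab}
Suppose that the Weil--Deligne representation $(r,N)$ of $V$ has a subobject $r_1$ equal to its own orthogonal. Then $\epsilon_\ell(V)=w_\ell(V)o_f(V)$ if $\ell\ne p$, and $\epsilon_p(V)\doteq(-1)^{\nu(V)}w_p(V)o_f(V)$ if $\ell=p$.
\end{lem}

\begin{proof}
We treat $\ell=p$. For $\ell\ne p$ one uses Galois representations in place of $(\varphi,\Gamma)$-modules and omits all terms involving $D_{\rm dR}$. The equalities are then exact, as all Euler characteristics vanish.

By \cite{Be}, $r_1$ corresponds to an exact sequence $0\to D_1\to D\to D_2\to0$ of de Rham $(\varphi,\Gamma)$-modules, where $D$ is attached to $V$ and $D_2=D_1^\vee$. The complex $U=\RG(D_1)$ is a Lagrangian, and Proposition \ref{atp} gives
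\begin{equation}\label{m1}
\epsilon_p(V)\doteq{\det}_{D_1}(-1)\,o_U=(-1)^{\sum i_j}\varepsilon(r)\,o_U .
\end{equation}
Here the $i_j$ are the jumps of the Hodge filtration of $D_1$, and we used $\varepsilon(r)=\det r_1(-1)$. Let $k$ be the number of $i_j\ge0$. The jumps of $D_2$ are the $-1-i_j$, so $\nu(V)\equiv k+\sum i_j\pmod2$.

Put $M=D_{\rm st}(D)\simeq r^I$, and define $M_1$ and $M_2=M/M_1$ likewise. The groups $H^0$ and $H^1_f$ of $D$ are functorially the cohomology of the complex
$$M^{N=0}\to M^{N=0}\oplus D_{\rm dR}(D)/\mathrm{Fil}^0,$$
whose first component is $1-\varphi$ (\cite{Na1}, \S2). Hence $\dim H^1_f(D_2)=h^0(D_2)+k=h^2(U)+k$. Also, the cokernel of $H^1_f(D)\to H^1_f(D_2)$ is $Z/(1-\varphi)Z$, where $Z$ is the cokernel of $M^{N=0}\to M_2^{N=0}$. The kernel of $H^1_f(D)\to H^1_f(D_2)$ is $H^1_f(D)\cap L_U$. By Lemma \ref{orient},
\begin{equation}\label{m2}
o_U=(-1)^{k+\dim Z/(1-\varphi)Z}\,o_f(V).
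\end{equation}

The form $\langle x,Ny\rangle$ on $M/M^{N=0}$ is symmetric, non-degenerate and invariant under $\varphi$. The image $M'$ of $M_1$ is isotropic for it, and $Z=M'^\perp/M'$. So $\varphi$ is an isometry of $Z$, and
$$(-1)^{\dim Z/(1-\varphi)Z}=\det(-\varphi\mid Z)=\det(-\varphi\mid M/M^{N=0}).$$
Together with (\ref{wv}), (\ref{m1}) and (\ref{m2}), this proves the lemma.
\end{proof}

The \emph{Witt class} of $V$ is the set of irreducible symplectic constituents of $r$ which have odd multiplicity. If $r_1$ is a maximal isotropic subobject of $(r,N)$, then $r_1^\perp/r_1$ is the sum of these constituents, provided that $E$ is large enough. So Lemma \ref{metab} applies exactly when the Witt class is empty.

\begin{cor}\label{delta}
If $\ell\ne p$, then $\epsilon_\ell(V)=w_\ell(V)o_f(V)$ for all symplectic $V$. If $\ell=p$, then
$$\epsilon_p(V)\doteq\delta(V)(-1)^{\nu(V)}w_p(V)o_f(V),$$
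where $\delta(V)=\pm1$ is multiplicative in orthogonal sums and depends only on the Witt class of $V$.
\end{cor}

\begin{proof}
For $\ell\ne p$, the formula holds for irreducible $V$ by \ref{away} (iii). Adding such representations to $V$, we can make its Witt class empty. For $\ell=p$, define $\delta$ by the formula, normalized in each dimension to be $1$ in the situation of Lemma \ref{metab}. With this normalization $\delta$ is multiplicative. If $V$ and $V'$ have the same Witt class, then $\delta(V)\delta(V')=\delta(V\oplus V')=1$. In particular $\delta(V)^2=1$.
\end{proof}

For a representation of $G_\Q$, we write $\delta(V)$ for the sign of its restriction to $G_{\Q_p}$.

\begin{prop}\label{global}
Let $S$ be a finite set of primes containing $p$. There is a determinantal function $u$ on $G_S$ such that $u(V)u(V^\vee)=1$ for all $V$, and $u(V)=s(V)\delta(V)$ for all geometric symplectic $V$.
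\end{prop}

\begin{proof}
Let $c$ be a complex conjugation and $M$ a finite $G_S$-module of $p$-power order. Put $C(M)=\bigoplus_{\ell\in S}\RG(\Q_\ell,M)$. Let $\RG_\infty(M)$ be the fibre of $\RG(G_S,M)\to\RG(\R,M)$, and let $\RG_c(M)$ be the fibre of $\RG_\infty(M)\to C(M)$. For each finite quotient $\Lambda$ of $\Omega=\Z_p[[G_S]]$, the complex $\RG_c(\Lambda)$ is perfect with trivial class in $K_0$, also for $p=2$ (\cite{Fl}, Theorem 5.1). Its trivializations form a finite set, so we can choose them compatibly. This gives a determinantal family of bases $\zeta(V)$ of $[\RG_c(V)]$.

Poitou--Tate duality identifies $\RG(G_S,M)$ with $\widehat{\RG}_c(M^\vee)^*[-3]$, where $\widehat{\RG}_c$ is formed with Tate cohomology at $\infty$ (\cite{Ne2}, Chap.~5). Let $B(M)$ be the cone of the resulting map $\RG_\infty(M)\to\RG_c(M^\vee)^*[-3]$. We claim that, functorially in $M$,
\begin{equation}\label{B}
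B(M)\simeq\bigl(M\xrightarrow{1-c}M\xrightarrow{1+c}M\bigr)\quad\text{in degrees }0,1,2.
\end{equation}

The cone of $\RG_c\to\widehat{\RG}_c$ computes the homology of $G_\R$. So $B(M)$ is the cone of a map $\RG(\R,M(-1))[-3]\to\RG(\R,M)$. The two sides are represented by the compact modules $\Omega/\Omega(1\pm c)$. By Yoneda's lemma, the map is determined by its effect $H^0(\R,M(-1))\to H^3(\R,M)$ for all $M$. This effect is dual to the composite
$$\widehat H^{-1}(\R,M^\vee)\to\widehat H^0_c(M^\vee)\to H_0(\R,M^\vee),$$
which is the natural inclusion. So it is the projection of $\ker(1+c)$ onto $\ker(1+c)/(1-c)M$. The inclusion of the terms of degree $\ge3$ into the periodic complex computing $\RG(\R,M)$ has the same effect. This proves (\ref{B}).

We obtain an isomorphism, defined already for the virtual objects over each $\Lambda$,
\begin{equation}\label{iso}
[\RG_c(V^\vee)]\simeq[\RG_c(V)]\otimes[C(V)]\otimes\det V .
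\end{equation}
Define $u$ by $\zeta(V^\vee)=u(V)\,\zeta(V)\prod_{\ell\in S}\epsilon_\ell(V)$. It is determinantal by \ref{away} and \ref{atp}. The function $u(1)^{d^+}u(\kappa)^{d^-}$ is determinantal too. Indeed, it is the determinant of $\alpha+\beta c$ for suitable $\alpha,\beta\in\widehat W$, since $u(1)\equiv u(\kappa)\pmod2$. Dividing by it, we arrange that $u(1)=u(\kappa)=1$.

In characteristic $0$, duality gives $[\RG_c(V^\vee)]=[\RG(G_S,V)]\otimes\det V^{c=-1}$. Up to $\doteq$, the isomorphism (\ref{iso}) then comes from the eigenspace decomposition of $V$ and the triangle
$$\RG(G_S,V)\to C(V)\to\RG(G_S,V^\vee)^*[-2].$$
The triangle for $V^\vee$ is the dual of this one, by the graded commutativity of cup products. Multiply the equations defining $u(V)$ and $u(V^\vee)$. The $\zeta$'s cancel, and \ref{away} (ii), \ref{atp} (ii) and the reciprocity law give
$$u(V)u(V^\vee)\doteq\prod_{\ell\in S}{\det}_{V|G_{\Q_\ell}}(-1)=(-1)^{d^-}.$$
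So $u(V)u(V^\vee)$ depends only on $d^\pm$. It is $1$ on sums of copies of $1$ and $\kappa$, hence it is always $1$.

Finally let $V$ be geometric and symplectic. Then $U=\RG(G_S,V)$ is a Lagrangian of $C=C(V)$, and $u(V)\doteq o_U/\prod\epsilon_\ell(V)$. Let $L=\bigoplus_{\ell\in S}H^1_f(\Q_\ell,V)$. Let $n$ be the common dimension of the kernels of $H^i(U)\to H^i(C)$ for $i=1,2$. Then
\begin{gather*}
\dim H^1_f(\Q,V)=n+\dim(L\cap L_U),\qquad h^2(U)=n+h^2(C)-h^0(U),\\
\dim L=h^2(C)+\tfrac12\dim V .
\end{gather*}
Lemma \ref{orient} gives $o_U\doteq(-1)^{\dim H^1_f(\Q,V)-h^0(U)}\prod o_f(V)$. By Corollary \ref{delta}, $u(V)\doteq s(V)\delta(V)$. Both sides equal $1$ on sums of copies of $1\oplus\kappa$, so they are equal.
\end{proof}

\begin{rem}
That an $\varepsilon$-isomorphism singles out a class of maximal isotropic subspaces of $H^1$, and so bears on the parity conjecture, is the idea of \cite{BKNO} in rank two. Lagrangian $(\varphi,\Gamma)$-submodules are used for parity questions in \cite{PX}, following \cite{Ne1}.
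\end{rem}

\section{Hecke characters}\label{hecke}

In this section we determine the sign $\delta$. For geometric symplectic representations of $G_\Q$ we now know that
\begin{equation}\label{cong}
\ovl V\simeq\ovl{V'}\quad\Longrightarrow\quad s(V)\delta(V)=s(V')\delta(V').
\end{equation}
For $p=2$ this follows from \ref{global} and \ref{rigid}, applied to $V\oplus V'$. For odd $p$ it follows from \ref{global} alone, since the signs $u(V)$ and $u(V')$ are congruent modulo the maximal ideal.

Fix an isomorphism $\C\simeq\ovl\Q_p$. Let $F$ be a totally real field of odd degree and $L/F$ a totally imaginary quadratic extension. Call a unitary character $\psi$ of the id\`ele class group $C_L$ \emph{admissible} if it restricts on $C_F$ to the character of $L/F$, and its infinite components are $z/|z|$ with respect to some CM type. Let $\psi_p$ be the $p$-adic character attached to $\psi|\cdot|^{1/2}$. Then $\Ind_L^F\psi_p$ is the symplectic representation of a Hilbert newform of parallel weight $2$ and trivial character. Put $V_\psi=\Ind_L^\Q\psi_p$.

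\begin{lem}\label{cm}
If $p=2$, or if {\rm(F)} holds, then $s(V_\psi)=1$.
\end{lem}

\begin{proof}
Let $p=2$. By \cite{FH}, Theorem B, there is a quadratic character $\xi$ of $C_F$, trivial at the places above $2$, such that the $L$-function of the twisted newform vanishes to order at most $1$ at the centre. As $[F:\Q]$ is odd, \cite{Zh}, Theorem A, applies to the associated abelian variety. Its rank over the Hecke field equals this order, and its Tate--Shafarevich group is finite. So $s=1$ for the twist. Twisting by $\xi$ changes neither the reduction nor $\delta$, and we conclude by (\ref{cong}). Under (F), the Selmer group has the dimension of the Mordell--Weil group over the Hecke field for every $p$, so $s(V_\psi)$ does not depend on $p$.
\end{proof}

\begin{prop}\label{trivial}
If $p=2$, or if {\rm(F)} holds, then $\delta=1$.
\end{prop}

\begin{proof}
Let $L_0/F_0$ be a quadratic extension of $p$-adic fields, and $\theta$ a character of $L_0^\times$ of finite order which restricts on $F_0^\times$ to the character of $L_0/F_0$. An irreducible symplectic representation of the Weil group is a representation with finite image twisted by $|\cdot|^{1/2}$. By the induction theorem for symplectic characters (\cite{Ma}, Part III), the Witt classes of the representations $\Ind_{L_0}^{\Q_p}\theta\otimes|\cdot|^{1/2}$ generate all Witt classes.

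By weak approximation, choose $L/F$ as above with completion $L_0/F_0$ at one place above $p$, and split at the other places above $p$. For every $\theta$ and every CM type there is an admissible $\psi$ with component $\theta$. Indeed, characters extend from closed subgroups, and $(L_\infty^\times\times L_0^\times)/(F_\infty^\times\times F_0^\times)$ is a compact subgroup of $C_L/C_F$. The split places do not contribute to the Witt class of $V_\psi$. So $\delta(V_\psi)$ depends only on $\theta$. We call it $\delta(\theta)$, and must show that it is $1$.

By (\ref{cong}) and Lemma \ref{cm}, $\delta(V_\psi)$ depends only on the reduction of $\psi_p$. A character $\alpha$ of $L_0^\times/F_0^\times$ of $p$-power order extends to one of $C_L/C_F$ of $p$-power order. Hence $\delta(\theta\alpha)=\delta(\theta)$ for such $\alpha$.

Suppose that $L_0/F_0$ is unramified. Take $\psi$ and $\psi'$ with the same $\theta$, whose CM types differ at a single embedding $\sigma$ of $L_0$. On $L_0^\times$ the quotient $\psi_p/\psi_p'$ is $x\mapsto\sigma(x/\bar x)^{\pm1}$. Let $\alpha$ be the Teichm\"uller lift of the reduction of $\psi_p/\psi'_p$. Its restriction $\alpha_0$ to $L_0^\times$ generates the group of characters of $L_0^\times/F_0^\times$ of order prime to $p$. As $\psi'\alpha$ is admissible and congruent to $\psi$, we get $\delta(\theta\alpha_0)=\delta(\theta)$. So $\delta(\theta)$ is independent of $\theta$. For unramified $\theta$ the Witt class is empty, hence $\delta(\theta)=1$.

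Suppose that $L_0/F_0$ is ramified and $p=2$. The Teichm\"uller lift of the reduction of $\psi_p$ is trivial on $C_F$. It is also trivial on $L_0^\times$, since $L_0^\times/F_0^\times$ is a pro-$2$ group. Dividing $\psi$ by it, we may assume that $\psi_p$ has trivial reduction. Then $\ovl V_\psi$ is twice the reduction of $\Ind_F^\Q1$. By \ref{rigid}, \ref{global} and \ref{cm}, we get $\delta(\theta)=1$.

If $L_0/F_0$ is ramified and $p$ is odd, we may assume that $\theta$ is tame. Then $\Ind_{L_0}^{F_0}\theta$ is either reducible or induced from the unramified quadratic extension of $F_0$. In both cases $\delta(\theta)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $K=\Q$. For large $S$, the function $u$ of \ref{global} satisfies $u(V)=1$ by \ref{rigid}, and $u(V)=s(V)$ by \ref{trivial}.
\end{proof}

\begin{rem}
Fixing a local sign above $2$ by means of \cite{FH} and \cite{Zh} is the method by which the Kramer--Tunnell formula is proved in \cite{DD}.
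\end{rem}

\section{Dihedral coverings}\label{dihedral}

In this section we assume (F) and prove Theorem \ref{full}. By (\ref{cong}) and \ref{trivial}, $s(V)$ depends only on $\ovl V$, for every $p$. Moreover $s(V'\oplus V'^\vee)=1$ by \ref{global}. We will use (F) to pass from one prime to another on Jacobians with a dihedral action, a device also employed in \cite{DGKM}.

Write $\sim$ for equality of virtual representations over $\ovl{\mathbb F}_2$ modulo those of the form $Y+Y^*$. By Theorem \ref{main}, $\ovl V\sim\ovl{V'}$ implies $s(V)=s(V')$.

\begin{lem}\label{jac}
Let $L/F$ be a quadratic extension of number fields, and $\chi$ a character of $G_L$ of odd order $n>1$ whose conjugate is $\chi^{-1}$. There is a geometric symplectic $2$-adic representation $V$ of $G_F$ with $\ovl V\sim\Ind_L^F\chi$ and $s(V)=1$.
\end{lem}

\begin{proof}
The representation $\Ind_L^F\chi$ cuts out a torsor over $F$ under the dihedral group $D_n$ of order $2n$. As $n$ is odd, $D_n$ has a generic Galois extension over $\Q$ (\cite{Sa}, Theorem 3.5). That is, there is a $D_n$-torsor over an open subset of an affine space which specializes to every torsor over $F$. Restricting it to a line, we get a $D_n$-covering of $\mathbb P^1_F$ which is \'etale over $x=0$ and $x=\infty$, with our torsor as fibre over $0$ and with split fibre over $\infty$.

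Choose $h\in F(x)$ with simple zeros at the branch points and with $h(0)=h(\infty)=1$. Let $\mathcal X$ be the smooth projective curve $y^n=h(x)$, and let $\mathcal X'$ be its double covering obtained by adjoining $\sqrt x$. Let $\mathcal Z\to\mathcal X'$ be the normalized pull-back of the $D_n$-covering. By Abhyankar's lemma, its inertia groups have order at most $2$.

For a character $\chi'$ of the cyclic subgroup of order $n$, let $\rho$ be the induced orthogonal representation of $D_n$. Let $\mathcal F$ be the corresponding $p$-adic sheaf on $\mathcal X$ or $\mathcal X'$, extended by direct image over the branch points. Put
$$V_p(\chi')=H^1(\mathcal X'_{\ovl F},\mathcal F)(1)=\bigl(\rho\otimes V_p(\mathrm{Pic}^0\mathcal Z)\bigr)^{D_n}.$$
This representation is geometric and symplectic. By (F), its Selmer group has the dimension of $(\rho\otimes\mathrm{Pic}^0\mathcal Z(F))^{D_n}$. Its root number is independent of $p$, by the compatibility of the Weil--Deligne representations of abelian varieties (\cite{BCGP}, Proposition 2.8.1, applied to the twists of $\mathrm{Pic}^0\mathcal Z$ by $D_n$-torsors). So $s(V_p(\chi'))$ is a sign $s(\chi')$ independent of $p$ and of the $p$-adic embedding of the coefficients.

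Suppose that $\chi'/\chi''$ has order a power of an odd prime $p$. Then the two sheaves are congruent away from the branch points. At a branch point the decomposition group equals the inertia group, so both stalks are trivial of rank $1$. Hence the two Euler characteristics, taken in the Grothendieck group of $G_F$, have the same reduction. The terms $H^0(1)$ and $H^2(1)$ are dual to each other, so they do not affect $s$. Thus $s(\chi')=s(\chi'')$. Removing one prime at a time from the order of $\chi$, we obtain $s(\chi)=s(1)$.

Now take $p=2$. The double covering $\mathcal X'\to\mathcal X$ is ramified exactly over $x=0$ and $x=\infty$, and both fibres of $\mathcal X$ are isomorphic to $\mu_n$. So after reduction
$$\RG(\mathcal X'_{\ovl F},\mathcal F)=2\,\RG(\mathcal X_{\ovl F},\mathcal F)-\ovl{\mathbb F}_2[\mu_n]\otimes(\Ind_L^F\chi'+1+1)$$
in the Grothendieck group. The first term on the right is twice a self-dual class, so it is $\sim0$. The permutation representation $\ovl{\mathbb F}_2[\mu_n]$ is self-dual, of odd dimension, and all its constituents are characters. So it is $\sim1$. Therefore $\ovl{V_2(\chi')}\sim\Ind_L^F\chi'$. For $\chi'=1$ this is $\sim0$, so $s(1)=1$ by Theorem \ref{main}. We can take $V=V_2(\chi)$.
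\end{proof}

\begin{proof}[Proof of Theorem \ref{full}]
We may assume that $K=\Q$. Apply Solomon's theorem and the decomposition (\ref{orbits}) to $\ovl V$. All constituents of the $U_\chi$ are trivial modulo the maximal ideal. The terms with $\chi=1$ are $\sim0$, because $U_1$ has even rank. So are the sums of the terms for $\chi$ and $\chi^{-1}$ when these lie in different orbits. Since $2\ovl V\sim0$, we find that $\ovl V\sim\sum_i\Ind_{L_i}^\Q\chi_i$, with $L_i/F_i$ and $\chi_i$ as in Lemma \ref{jac}. Let $V_i$ be the representations given by that lemma, and put $V'=\bigoplus\Ind_{F_i}^\Q V_i$. Then $\ovl V\sim\ovl{V'}$, so $s(V)=s(V')=1$.
\end{proof}

\end{document}
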